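\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\fC}{\mathfrak C}
\newcommand{\bS}{\mathbf S}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\let\leq\leqslant
\let\geq\geqslant

\title{The critical window for percolation on finite graphs\\ with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

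\begin{document}
\maketitle

\begin{abstract}
We prove that the Erd\H{o}s--R\'enyi critical window appears on every regular expander whose degree is large in terms of its spectral gap, with no assumption of symmetry, randomness or girth. The window has relative width $n^{-1/3}$, the component sizes in it, rescaled by $n^{-2/3}$, converge to Aldous's Brownian excursion lengths, and at relative distance $\eps$ above it the largest component has order $\eps n$. The degree may be a constant or grow at any rate. This confirms a conjecture of Nachmias for such degrees, and extends it beyond transitive graphs. The same holds for irregular graphs with a spectral gap and a flat leading eigenvector, where the window lies at $(1+O(1/\lambda+n^{-1/3}))/\lambda$ for spectral radius $\lambda$. We also show that some lower bound on the degree is necessary.
\end{abstract}

\section{Introduction}
For an $n$-vertex graph $G$ and $p\in[0,1]$, let $G_p$ be the random subgraph that contains each edge independently with probability $p$, and let $\cC_1,\cC_2,\dots$ be its components in decreasing order of size. Erd\H{o}s and R\'enyi \cite{ER} found that on the complete graph a giant component emerges around $p=1/n$. Bollob\'as \cite{Bol} and \L uczak \cite{Luc} showed that the transition takes place in a \emph{critical window} of relative width $n^{-1/3}$, and Aldous \cite{Ald} described this window exactly. For $u\in\mathbb R$ and a standard Brownian motion $W$, let $\boldsymbol\gamma(u)$ be the decreasing sequence of lengths of the excursions of $W(s)+us-s^2/2$ above its running minimum.

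\begin{theorem}[Aldous]\label{thm:ER}
If $G=K_n$ and $p=(1+un^{-1/3})/n$, then $n^{-2/3}(|\cC_1|,|\cC_2|,\dots)\to\boldsymbol\gamma(u)$ in distribution in $\ell^2$.
\end{theorem}

A basic aim of percolation theory on finite graphs is to find out how much of this survives when $K_n$ is replaced by another graph. The location of the transition is well understood up to a factor $1\pm\eps$. It is $1/d$ for the $d$-dimensional hypercube, by Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, and for $d$-regular graphs whose nontrivial eigenvalues are $o(d)$, by Frieze, Krivelevich and Martin \cite{FKM}. For dense graphs it is $1/\lambda(G)$, where $\lambda(G)$ is the spectral radius, by Bollob\'as, Borgs, Chayes and Riordan \cite{BBCR}. Recently Christoph, Morawski and Wigderson \cite{CMW} proved that, in a suitable sense, $1/\lambda(G)$ is the critical probability of every finite graph.

Much less is known inside the window. Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS} found components of order $n^{2/3}$ on vertex-transitive graphs satisfying a triangle condition. Nachmias \cite{Nac} and van der Hofstad and Nachmias \cite{HN} determined the window on transitive graphs satisfying random walk conditions, which hold for the hypercube and for transitive expanders of suitably large girth or degree. The limit in Theorem~\ref{thm:ER} was obtained under the conditions of \cite{HN} by Blanc-Renaudie, Broutin and Nachmias \cite{BBN}, and on high-dimensional tori by Blanc-Renaudie and Nachmias \cite{BN}. Without transitivity, there are results for random hosts, such as random regular graphs \cite{NP}, and for weighted graphs converging to a graphon \cite{BBBSW}. For general expanders of bounded degree, Benjamini, Boucheron, Lugosi and Rossignol \cite{BBLR} bounded the width of the threshold for a component of given linear size by $O((\log n)^{-1/3})$. (For a different model, the level sets of the Gaussian free field, Goswami and Pal \cite{GP} obtained mean-field estimates on all such graphs.)

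Nachmias \cite[Section 6]{Nac} conjectured that his theorem on transitive expanders of large girth holds for any expander family, around a different critical probability. Bounded-degree expanders of low girth are also singled out in \cite[Section 1.5]{HN} as a case that needs new ideas. The difficulty is that short cycles can shift the critical probability by much more than the width of the window, so that there is no explicit branching process to compare with. If the graph has no symmetry, their effect also varies from place to place.

\subsection{Main results: the critical window on general expanders}
Write $\lambda_2(G)$ for the second largest adjacency eigenvalue of $G$. Our first result says that a spectral gap is enough for Theorem~\ref{thm:ER}, once the degree exceeds a constant. All asymptotic statements concern sequences of graphs with $n\to\infty$.

\begin{theorem}\label{thm:regular}
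For every $\delta\in(0,1)$ there is $d_0$ with the following property. Let $G$ be an $n$-vertex $d$-regular graph with $d=d(n)\geq d_0$ and $\lambda_2(G)\leq(1-\delta)d$. Then there are $p_c=p_c(G)$ and $a,b=\Theta(1)$ such that, for every fixed $u\in\mathbb R$ and $p=(1+bun^{-1/3})p_c$,
\[
 an^{-2/3}(|\cC_1|,|\cC_2|,\dots)\to\boldsymbol\gamma(u)\quad\text{in distribution in }\ell^2.
\]
If $d\to\infty$, however slowly, then one can take $a=b=1$.
\end{theorem}

This proves Nachmias's conjecture for $d\geq d_0(\delta)$, whether or not the graphs are transitive, and identifies the limiting law. Since every graph with an edge has an eigenvalue at most $-1$, it also gives an absolute constant $c>0$ such that the conclusion holds for all $d$-regular graphs whose nontrivial eigenvalues are at most $cd$ in absolute value. In particular, it covers all the pseudorandom graphs of \cite{FKM}.

Regularity is not needed either, as long as the leading eigenvector is spread over the graph.

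\begin{definition}
A connected graph $G$ is a \emph{$\delta$-expander} if $\lambda_2(G)\leq(1-\delta)\lambda(G)$ and the positive eigenvector $\phi$ with eigenvalue $\lambda(G)$ satisfies $\min\phi\geq\delta\max\phi$.
\end{definition}

Our main theorem describes the three phases on these graphs. Let $\chi=\frac1n\E\sum_i|\cC_i|^2$ be the expected size of the component of a uniformly random vertex, and let $\|\phi\|_q=(\frac1n\sum_x\phi(x)^q)^{1/q}$. We write $X=O_P(y)$ if $X/y$ is tight, and $X=\Theta_P(y)$ if $y/X$ is tight as well.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there are $\lambda_0,\eps_0>0$ with the following property. Let $G$ be an $n$-vertex $\delta$-expander with $\lambda=\lambda(G)\geq\lambda_0$. Then there are $a,b=\Theta(1)$ and
\[
 p_c=\frac{1+O(1/\lambda+n^{-1/3})}{\lambda}
\]
such that the following hold for every fixed $u\in\mathbb R$ and every $\eps=\eps(n)\leq\eps_0$ with $\eps^3n\to\infty$.
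\begin{enumerate}[label={\rm\bf\Roman*}]
\item \textnormal{(Supercritical phase).} If $p=(1+\eps)p_c$, then $\chi=\Theta(\eps^2n)$ and $|\cC_1|=\Theta_P(\eps n)$.
\item \textnormal{(Critical window).} If $p=(1+bun^{-1/3})p_c$, then
\[
 an^{-2/3}(|\cC_1|,|\cC_2|,\dots)\to\boldsymbol\gamma(u)\quad\text{in distribution in }\ell^2.
\]
\item \textnormal{(Subcritical phase).} If $p=(1-\eps)p_c$, then $\chi=\Theta(1/\eps)$ and $|\cC_1|=O_P\bigl(n^{2/3}/\sqrt{\eps^3n}\bigr)$.
\end{enumerate}
If $\lambda\to\infty$, then one can take $a=\|\phi\|_3/\|\phi\|_1$ and $b=\|\phi\|_3^2/\|\phi\|_2^2$.
\end{theorem}

Theorem~\ref{thm:regular} is the case of constant $\phi$. Theorem~\ref{thm:main} also tells us how accurate the value $1/\lambda$ of \cite{BBCR,CMW} is on these graphs: it lies inside the window whenever $\lambda=\Omega(n^{1/3})$. This range is optimal. On a $d$-regular graph, counting paths gives $\chi\leq d+1$ at $p=1/d$, so $|\cC_1|=O_P(\sqrt{nd})$, which is below $n^{2/3}$ if $d=o(n^{1/3})$. Finally, the assumption $\lambda\geq\lambda_0$ cannot be dropped, as Proposition~\ref{prop:example} gives cubic expanders for which the conclusion is false.

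We continue with notation and an outline of the proof. Section~\ref{sec:prelim} contains preliminary estimates, Section~\ref{sec:chi} studies the growth of $\chi$, and Section~\ref{sec:edges} counts the edges of $G$ between two components. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proofs} and end with remarks in Section~\ref{sec:remarks}.

\subsection{Notation}
From now on $G$ is a $\delta$-expander with vertex set $V$, and $n$ is large. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\Theta(\cdot)$, depend only on $\delta$. For $f,g\colon V\to\mathbb R$ and $S\subseteq V$ we write $f(S)=\sum_{x\in S}f(x)$ and $\ip fg=\frac1n\sum_xf(x)g(x)$, and $\|f\|_q$ is normalised as above. Products and powers of functions are pointwise, and inequalities between matrices are entrywise. The diagonal matrix with diagonal $f$ is $D_f$. The trace and the Frobenius norm $\|\cdot\|_F$ are not normalised, and $\|\cdot\|_{\rm op}$ is the Euclidean operator norm. We write $\E[X;\mathcal E]$ for $\E[X\one_{\mathcal E}]$.

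We take $\|\phi\|_2=1$, so that $\delta\leq\phi\leq1/\delta$. With $A_G$ the adjacency matrix, put
\[
 P=A_G/\lambda,\qquad N=(I+P)/2,\qquad \Pi f=\ip\phi f\phi,\qquad P(A,B)=\sum_{x\in A,\,y\in B}P(x,y).
\]

\subsection{Proof outline}
We add the edges in continuous time and follow the general plan of \cite{BBSW,BBN}. We stop just below the window and contract each component to a vertex. If the number of edges of $G$ between two components $A,B$ were proportional to $|A||B|$, the rest of the process would be a multiplicative random graph, whose limit was found by Aldous. Two new ingredients let us carry this out.

The first replaces transitivity. Let $h(x)$ be the expected size of the component of $x$. Looking at the first edge of a path gives $h\leq1+pA_Gh$. Iterating such an inequality up to the mixing time, as in \cite{HN}, costs a factor $(p\lambda)^{\Theta(\log n)}$, which here may be a power of $n$. However, a bounded number of iterations already shows that $\|h\|_{20}=O(\|h\|_1)$. The same argument applies to the connection probabilities once the contribution of short walks is subtracted. This controls all the errors caused by two components meeting.

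The second ingredient is a law of large numbers along components. Fix one component $S$, and consider the density of edges from $S$ to each other component. When two components merge, their densities are averaged, so a convex function of the densities decreases. There are $\Omega(\log n)$ scales below the window, and at one of them it hardly decreases. At that scale, neighbouring components have almost the same density. Components a few steps apart are also almost independent, and so the spectral gap forces the density to be almost constant. The argument never computes this constant, which is why short cycles do no harm.

\section{Preliminaries}\label{sec:prelim}
We first collect facts that hold on every graph, and then derive the consequences of the spectral gap.

\subsection{Percolation in continuous time}
Give the edges independent exponential clocks of rate $1/\lambda$, and let $G(t)$ consist of the edges whose clock has rung by time $t$. Thus $G(t)$ has the law of $G_p$ with $p=1-e^{-t/\lambda}\leq t/\lambda$. Let $\fC_t$ be the set of its components, viewed as vertex sets, and let $K_x(t)$ be the one containing $x$. Define
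\[
 T_t(x,y)=\Pr[y\in K_x(t)],\qquad h_t=T_t\one,\qquad\chi_t=\|h_t\|_1,\qquad w_t=h_t/\chi_t.
\]
We omit $t$ when it is clear. A superscript $S$ refers to the same process on $G-S$, with $K_x^S=\emptyset$ for $x\in S$. Note that $T^S\leq T$. We often use that, given $K_x(t)=K$ and the clocks of the edges meeting $K$, the clocks in $G-K$ have their original law. For instance, for $f\geq0$ we get
\begin{equation}\label{eq:deriv}
 \frac{d}{dt}\ip f{T_tf}=\frac1n\E\sum_{A\neq B\in\fC_t}P(A,B)f(A)f(B)\leq\ip{T_tf}{PT_tf},
\end{equation}
where such sums are over ordered pairs. Splitting a path at a vertex of $K$ and applying the BK inequality \cite{BK} gives
\begin{equation}\label{eq:delete}
 T^Sf-T^{S\cup K}f\leq T(\one_KTf)\qquad(f\geq0).
\end{equation}
We also use the tree-graph inequalities of Aizenman and Newman \cite{AN}. They state that
\begin{equation}\label{eq:tree}
 \E[|K_x|;y\in K_x]\leq\chi\,(TD_wT)(x,y),\qquad \E|K_x|^2\leq T(h^2)(x),
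\end{equation}
and, more generally, that $\E|K_x|^j$ is at most a constant depending on $j$ times $\sum_{f\in\mathcal U_j}f(x)$. Here $\mathcal U_1=\{h\}$ and $\mathcal U_j=\{T(fg):f\in\mathcal U_i,\ g\in\mathcal U_{j-i},\ 0<i<j\}$.

\begin{lemma}[Elementary estimates]\label{lem:basic}
Let $0\leq s\leq t$, $S\subseteq V$ and $v\geq0$.
\begin{enumerate}[label={\rm(\alph*)}]
\item Let $K=K_x^S(t)$, and let $G'(s)$ be an independent copy of $G(s)$. Let $B'$ and $B$ be the components of $y$ in $G'(s)-S$ and in $G'(s)-S-K$. Then
\[
 \E\bigl[|K|\,v(B'\setminus B)\bigr]\leq\chi_t\,(T_tD_{w_t}T_tD_{T_sv}T_t)(x,y).
\]
\item Put $\Gamma_{s,t}v=v+(t-s)PT_tv$. Then $\E[v(K_x^S(t))\mid K_x^S(s)=A]\leq(\Gamma_{s,t}v)(A)$. Further, for disjoint $A,B$, let $\mathcal P(A,B)$ be the set of pairs $(x,y)$ for which $G(t)$ has two disjoint paths, one from $A$ to $x$ avoiding $B$ and one from $B$ to $y$ avoiding $A$. Then
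\[
 \E\Bigl[\sum_{(x,y)\in\mathcal P(A,B)}v(x)v(y)\Bigm|A,B\in\fC_s\Bigr]\leq(\Gamma_{s,t}v)(A)\,(\Gamma_{s,t}v)(B).
\]
\item For $t>0$, $x\notin S$ and $z\in V$,
\[
 (PT_t^S)(x,z)\leq t^{-1}T_t^S(x,z)+\sum_yP(x,y)\Pr[x,y\in K_z^S(t)].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), condition on $K$ and apply \eqref{eq:delete}, and then use \eqref{eq:tree} and $T_s\leq T_t$.

For (b), the conditioning leaves independent all edges that do not lie inside a given component. Those that leave a given component are present at time $t$ with probability at most $(t-s)/\lambda$, and the others keep their law. A shortest path from $A$ to a vertex outside $A$ is an edge leaving $A$ followed by a path outside $A$. A union bound gives the first claim, and together with the BK inequality it gives the second.

In (c), we must bound $\sum_yP(x,y)\Pr[y\in K_z^S,\ x\notin K_z^S]$, and may assume $z\neq x$. With $J=P(\{x\},K_z^{S\cup\{x\}})$, this sum equals $\E[Je^{-tJ}]\leq t^{-1}\E[1-e^{-tJ}]=t^{-1}T^S(x,z)$.
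\end{proof}

We need two further known results. The first holds for percolation on any finite graph.

\begin{theorem}[{Hutchcroft \cite[Theorem 2.2]{Hut1}}]\label{thm:tight}
Let $M$ be the least integer with $\Pr[|\cC_1|\geq M]\leq1/e$. For every $r\geq1$ and every vertex $x$,
\[
 \Pr[|\cC_1|\geq rM]\leq e^{-r/9},\quad\Pr[|\cC_1|<M/r]\leq27/r,\quad\Pr[|K_x|\geq rM]\leq e^{1-r/9}\Pr[|K_x|\geq M].
\]
\end{theorem}

\begin{theorem}[{Aldous \cite[Proposition 4]{Ald}}]\label{thm:aldous}
For each $n$, take $q>0$ and finitely many weights $x_i>0$, and put $\sigma_j=\sum_ix_i^j$. Join each pair $i,i'$ independently with probability $1-e^{-qx_ix_{i'}}$. If
\[
 \sigma_3/\sigma_2^3\to1,\qquad q-1/\sigma_2\to u,\qquad\max_ix_i/\sigma_2\to0,
\]
then the decreasing sequence of component weights converges to $\boldsymbol\gamma(u)$ in distribution in $\ell^2$.
\end{theorem}

\subsection{The expected component size as a weight vector}
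Since $P\phi=\phi$, all row and column sums of $P^j$ and $N^j$ lie in $[\delta,1/\delta]$. In particular, these matrices have norm at most $1/\delta$ for every $\|\cdot\|_q$, and all degrees are at most $\lambda/\delta$. Also $\|N^j-\Pi\|_{\rm op}\leq(1-\delta/2)^j$. By Riesz--Thorin interpolation between $q=2$ and $q=\infty$, there is $\zeta=\zeta(\delta)<1$ with
\begin{equation}\label{eq:gap}
 \|(N^j-\Pi)f\|_q\leq C\zeta^j\|f\|_q\qquad(2\leq q\leq20).
\end{equation}
Fix $j_0$ with $C\zeta^{j_0}\leq1/4$. Then fix $\tau=1+\beta$, where $0<\beta\leq\delta/20$ and $\tau^{j_0}\leq2$. \emph{From now on, all times are at most $\tau$.}

\begin{lemma}[Almost subharmonic functions are spread out]\label{lem:RH}
If $f,g\geq0$ and $g\leq f+\tau Ng$, then $\|g\|_q\leq C(\|f\|_q+\|g\|_1)$ for $2\leq q\leq20$.
\end{lemma}
\begin{proof}
Iterating gives $g\leq2\sum_{j<j_0}N^jf+2N^{j_0}g$. By \eqref{eq:gap}, $\|N^{j_0}g\|_q\leq\delta^{-2}\|g\|_1+\|g\|_q/4$. Take norms and rearrange.
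\end{proof}

Looking at the first edge of a path gives $T_t\leq I+tPT_t$, and hence $T_t\leq I+\tau NT_t$. So the lemma applies to $g=Tf$. Taking $f=\one$ first, we obtain for $f\geq0$ and $2\leq q\leq20$ that
\begin{equation}\label{eq:norms}
 \|w\|_{20}\leq C,\qquad\|Tf\|_q\leq C\|f\|_q+C\chi\ip wf\leq C\chi\|f\|_q.
\end{equation}
We will use \eqref{eq:norms} together with H\"older's inequality without further comment. For example, induction gives $\|f\|_{20/j}\leq C\chi^{2j-1}$ for $f\in\mathcal U_j$ and $j\leq5$, so
\begin{equation}\label{eq:moments}
 m_j(t):=\frac1n\E\sum_{A\in\fC_t}|A|^{j+1}\leq C\chi_t^{2j-1}\qquad(1\leq j\leq5).
\end{equation}

There is a weaker bound in the other direction. For $t\geq1/2$, Lemma~\ref{lem:basic}(c) implies
\begin{equation}\label{eq:super}
 Ph_t^S\leq Ch_t^S\quad\text{outside }S.
\end{equation}
Thus $w\geq C^{-j}N^jw\geq C^{-j}(\delta^2-|(N^j-\Pi)w|)$ for every $j$. By \eqref{eq:gap} and Markov's inequality,
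\begin{equation}\label{eq:lower}
 \tfrac1n\bigl|\{x:w_t(x)<\xi\}\bigr|\to0\quad\text{as }\xi\to0,\text{ uniformly in $G$ and }t\geq1/2.
\end{equation}

Next we bound the sums that arise from \eqref{eq:tree} and Lemma~\ref{lem:basic}(a). The idea is to dominate $T$ by a bounded operator, coming from short walks, plus a matrix whose entries are typically $O(\bar\chi/n)$, where $\bar\chi=\chi+n^{1/10}$.

\begin{lemma}[Diagram estimates]\label{lem:diagram}
Let $v,v'\geq0$ satisfy $\|v\|_4,\|v'\|_4=O(1)$, and let $Q\geq0$ be a symmetric matrix with $\|Q\|_{\rm op}\leq1$. Then
\begin{enumerate}[label={\rm(\alph*)}]
\item $\tr(PTD_vT)\leq C(n/\lambda+\bar\chi^2)$,
\item $\tr(QTD_vTD_{v'}T)\leq C(\sqrt n\,\|Q\|_F+\sqrt n\,\bar\chi+\bar\chi^3)$,
\item $\|TD_vT\|_F\leq C(\sqrt n+\bar\chi^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell=\lceil(2/\delta)\log n\rceil$. Then $\tau^\ell\leq2n^{1/10}$, and all entries of $N^\ell$ are at most $C/n$. Put $L_0=\sum_{j<\ell}\tau^jN^j$, and let $Y$ be the entrywise positive part of $T-L_0$. From $T\leq I+\tau NT$ and $L_0=I+\tau NL_0-\tau^\ell N^\ell$ we get
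\[
 Y\leq\tau^\ell N^\ell+\tau NY.
\]
As $Y\leq T$, Lemma~\ref{lem:RH} applied to each column gives $\|nY(\cdot,y)\|_4\leq C(n^{1/10}+h(y))$. Now set $L=L_0(I-\Pi)$ and $Z=Y+L_0\Pi$. Then $0\leq T\leq L+Z$, and $\|L\|_{\rm op}\leq C$ because $\tau(1-\delta/2)\leq1-\delta/4$. The entries of $L_0\Pi$ are $O(n^{1/10}/n)$, so $n^{-2}\sum_{x,y}(nZ(x,y))^4\leq C\bar\chi^4$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Z}
 \|D_fZD_g\|_F\leq C\bar\chi\|f\|_4\|g\|_4\quad\text{for all }f,g.
\end{equation}
Each of the three expressions is increasing in the entries of $T$. We may therefore replace $T$ by $L+Z$ and expand.

Part (c) follows from \eqref{eq:Z} and $\|D_v\|_F\leq C\sqrt n$. For (b), note that $D_v$ and $D_{v'}$ have Schatten $4$-norm $O(n^{1/4})$. By H\"older's inequality for Schatten norms, the term with no $Z$ is $O(\sqrt n\|Q\|_F)$, and the terms with one $Z$ are $O(\sqrt n\|Z\|_F)$. In each remaining term, both diagonal matrices stand next to a $Z$, so \eqref{eq:Z} bounds the term by $C\bar\chi^3$.

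For (a), we have $P(x,x)=0$ and $P^2(x,x)\leq C/\lambda$, so $\|P\|_F^2\leq Cn/\lambda$. The terms containing $Z$ are therefore $O(\sqrt{n/\lambda}\,\bar\chi+\bar\chi^2)$. Finally, $L=g(P)$, where $g(1)=0$ and $g(z)=\sum_{j<\ell}(\tau(1+z)/2)^j$ on $[-1,1-\delta]$. On this interval $g$ and $g'$ are $O(1)$. Hence $zg(z)^2\leq g(0)^2z+Cz^2$ on the spectrum of $P$. It follows that $(LPL)(x,x)\leq C/\lambda$, and so $\tr(PLD_vL)\leq Cn/\lambda$.
\end{proof}

\section{The expected size of a component}\label{sec:chi}
In this section we locate the window and determine the order of $\chi$ on both sides of it. As in \cite{BCHSS}, our reference point is the time at which $\chi$ is a small multiple of $n^{1/3}$. Up to that time we use the differential inequality of Aizenman and Newman \cite{AN}. To locate it we weight the vertices by $\phi$, in the spirit of \cite{CMW}.

\begin{proposition}[Below the window]\label{prop:below}
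There are $c_*,\lambda_0>0$ depending only on $\delta$ such that, if $\lambda\geq\lambda_0$, the time $t_*$ with $\chi_{t_*}=c_*n^{1/3}$ satisfies $t_*\leq1+\beta/2$ and $t_*=1+O(1/\lambda+n^{-1/3})$. Moreover, $\chi_t'=\Theta(\chi_t^2)$ for $t\leq t_*$.
\end{proposition}
\begin{proof}
Multiply Lemma~\ref{lem:basic}(c), with $S=\emptyset$, by $\phi(x)\phi(z)/n$ and sum. Since $P\phi=\phi$, \eqref{eq:tree} and Lemma~\ref{lem:diagram}(a) give
\[
 (1-1/t)\ip\phi{T\phi}\leq C\chi\tr(PTD_wT)/n\leq C\chi\,(1/\lambda+\bar\chi^2/n).
\]
As $\ip\phi{T\phi}\geq\delta^2\chi$, every $t\leq\tau$ satisfies $t\leq1+C(1/\lambda+\bar\chi_t^2/n)$. For $c_*\leq1$ and $\lambda_0$ large, applying this to $t=\min\{t_*,\tau\}$ proves the upper bounds on $t_*$. For $t<1$ we have $T\leq\sum_jt^jP^j$, so $\chi_t\leq1/(1-t)$. This proves the lower bound.

By \eqref{eq:deriv}, Lemma~\ref{lem:basic}(a) and Lemma~\ref{lem:diagram}(b),
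\begin{equation}\label{eq:triangle}
 0\leq\ip w{Pw}-\frac{\chi'}{\chi^2}\leq\frac1n\tr(PTD_wTD_wT)\leq C\Bigl(\frac1{\sqrt\lambda}+\frac{\bar\chi}{\sqrt n}+\frac{\bar\chi^3}n\Bigr).
\end{equation}
Since $h\leq1+2Ph$ and $Ph\geq\delta$, we have $\delta/3\leq\ip w{Pw}\leq C$. It remains to take $c_*$ small and $\lambda_0$ large.
\end{proof}

We assume $\lambda\geq\lambda_0$ from now on. We record that $\chi_{1/2}\leq2$, and that
\begin{equation}\label{eq:time}
 t-s=\Theta(1/\chi_s-1/\chi_t)\qquad(s\leq t\leq t_*).
\end{equation}
The next lemma shows that components much smaller than $\chi^2$ contribute little. Its first part uses the entropy method of Dewan and Muirhead \cite{DM} and Hutchcroft \cite{Hut2}.

\begin{lemma}[Small components]\label{lem:small}
\leavevmode
\begin{enumerate}[label={\rm(\alph*)}]
\item If $k\geq1$ and $t\leq t_*+k^{-1/2}$, then the functions $x\mapsto\Pr[|K_x(t)|\geq k]$ and $x\mapsto\E\min\{|K_x(t)|,k\}$ have $2$-norms $O(k^{-1/2})$ and $O(k^{1/2})$, respectively.
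\item Let $s\leq t_*$, $\xi>0$ and $v\geq0$. There is a function $\psi$ with $\|\psi\|_2\leq C\xi^{1/4}\|v\|_4$ such that, for all $S$ and $x$,
\[
 \E\bigl[v(K_x^S(s));\,|K_x^S(s)|\leq\xi\chi_s^2\bigr]\leq\chi_s\psi(x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the second bound follows by integrating the first. For $t<1/2$ the first follows from Markov's inequality. Otherwise, let $s\leq\min\{t,t_*\}$ be maximal with $\chi_s\leq\sqrt k$. Then $t-s\leq Ck^{-1/2}$ by \eqref{eq:time}. Explore $K_x$ one edge at a time. At time $s$, this takes at most $\lambda h_s(x)/\delta$ queries on average. The relative entropy of the state of one edge at time $s$, with respect to its state at time $t$, is $O((t-s)^2/\lambda)$. By the chain rule, the relative entropy of the whole exploration is $O(h_s(x)/k)$. This bounds the squared difference between the square roots of the two probabilities of any event. Hence
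\[
 \Pr[|K_x(t)|\geq k]\leq2\Pr[|K_x(s)|\geq k]+Ch_s(x)/k\leq Ch_s(x)/k\leq Ck^{-1/2}w_s(x).
\]
For (b), use $v(K)^2\leq|K|\,v^2(K)$ and the Cauchy--Schwarz inequality. They allow us to take $\psi(x)=\chi_s^{-1}\bigl(\E\min\{|K_x(s)|,\xi\chi_s^2\}\cdot T_s(v^2)(x)\bigr)^{1/2}$, whose norm is bounded by (a) and \eqref{eq:norms}.
\end{proof}

Taking $v=\one$ and a small constant $\xi$ in (b), and using \eqref{eq:moments}, we get
\begin{equation}\label{eq:m2}
 m_2(s)=\Theta(\chi_s^3)\qquad(s\leq t_*).
\end{equation}

To go above the window, we study how fast a given component grows. Put $\capa_t(S)=(Ph_t^S)(S)$, which is increasing in $t$. The \emph{size-biased component} at time $t$ is a random set $\bS$ with $\Pr[\bS=S]=|S|^2\Pr[S\in\fC_t]/(n\chi_t)$. The definitions and \eqref{eq:deriv} give
\begin{equation}\label{eq:biased}
 \E\frac{g(\bS)}{|\bS|}=\ip{w_t}g\ \text{ for all }g,\qquad\E|\bS|=\frac{m_2(t)}{\chi_t},\qquad\chi_t'=\chi_t\,\E\frac{\capa_t(\bS)}{|\bS|}.
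\end{equation}
We will bound $\capa_t(\bS)$ from below by going back to a time $s$ at which most components miss $\bS$.

\begin{proposition}[Above the window]\label{prop:above}
If $n^{-1/3}\leq\eps\leq\beta/2$, then $\chi_{t_*+\eps}=\Theta(\eps^2n)$. If also $\eps^3n\to\infty$, then the largest component of $G(t_*+\eps)$ has size $\Theta_P(\eps n)$.
\end{proposition}
\begin{proof}
Let $M$ be as in Theorem~\ref{thm:tight}. At any time, Markov's inequality gives $M\leq C\sqrt{n\chi}$. The theorem gives $\E|K_x|^j\leq C\E\min\{|K_x|,M\}^j$ for $j=1,2$, so $m_2\leq CM\chi$. At time $t_*+\eps$, the case $j=1$ and Lemma~\ref{lem:small}(a) with $k=\eps^{-2}$ yield
\[
 \chi\leq C(1/\eps+\eps M)\leq C(1/\eps+\eps\sqrt{n\chi}).
\]
Thus $\chi=O(\eps^2n)$ and $M=O(\eps n)$. Once we know $\chi=\Omega(\eps^2n)$, the first inequality gives $M=\Omega(\eps n)$ when $\eps^3n\to\infty$, and Theorem~\ref{thm:tight} finishes the proof. It therefore suffices to show that
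\begin{equation}\label{eq:growth}
 \chi_t'\geq c\sqrt{n\chi_t}\quad\text{whenever }t\geq t_*\text{ and }\chi_t\leq cn.
\end{equation}

Let $R$ be a large constant and $c_1$ a small one, and define $s$ by $\chi_s=c_1\sqrt{n/\chi_t}$. For $c_1\leq c_*^{3/2}$ and $c\leq c_1^2/4$ we have $1/2\leq s\leq t_*$. By \eqref{eq:super}, $Nh_s^S\leq Ch_s^S+\one_SPh_s^S$ for every $S$. Iterating, and using that $h_s^S$ vanishes on $S$, gives $(N^Rh_s^S)(S)\leq C^R\capa_s(S)$.

Let $\bS$ be size-biased at time $t$, and put $\theta=|\bS|/n$, $f_1=N^R\one_{\bS}$ and $f_2=w_s\one_{\bS}$. By \eqref{eq:delete},
\begin{equation}\label{eq:cap}
 \frac{\capa_t(\bS)}{|\bS|}\geq C^{-R}\theta^{-1}\ip{f_1}{h_s^{\bS}}\geq C^{-R}\chi_s\Bigl(\theta^{-1}\ip{f_1}{w_s}-\theta^{-1}\ip{f_1}{T_sf_2}\Bigr).
\end{equation}
Since $\E|\bS|\leq C\sqrt{n\chi_t}$, there is an event $\mathcal E$ of probability at least $1/2$ on which $\theta\chi_s\leq Cc_1$. As $\Pi w_s\geq\delta^2$, \eqref{eq:gap} and \eqref{eq:biased} give
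\[
 \E[\theta^{-1}\ip{f_1}{w_s};\mathcal E]\geq\delta^2/2-C\zeta^R.
\]
For the other term, \eqref{eq:deriv} and \eqref{eq:norms} show that
\[
 \ip{f_i}{T_sf_i}\leq C\|f_i\|_2^2+C\int_0^s\chi_r^2\ip{w_r}{f_i}^2\,dr.
\]
Here $\int_0^s\chi_r^2\,dr\leq C\chi_s$. Also $\theta^{-1}\ip{w_r}{f_i}$ is the average over $\bS$ of $g=N^Rw_r$ or $g=w_rw_s$, so its second moment is at most $\ip{w_t}{g^2}\leq C$. Finally, $\theta^{-1}\|f_1\|_2^2\leq C(\zeta^{2R}+\theta)$ and $\E[\theta^{-1}\|f_2\|_2^2]=\ip{w_t}{w_s^2}\leq C$. Hence
\[
 \E[\theta^{-1}\ip{f_1}{T_sf_1};\mathcal E]\leq C(\zeta^{2R}+c_1),\qquad\E[\theta^{-1}\ip{f_2}{T_sf_2};\mathcal E]\leq C.
\]
The matrix $T_s=\E\sum_{A\in\fC_s}\one_A\one_A^{\mathsf T}$ is positive semidefinite. By the Cauchy--Schwarz inequality, $\E[\theta^{-1}\ip{f_1}{T_sf_2};\mathcal E]\leq C(\zeta^{2R}+c_1)^{1/2}$. The constants $C$ do not depend on $R$ or $c_1$. Choosing these suitably and integrating \eqref{eq:cap} over $\mathcal E$, we get $\chi_t'\geq c\chi_t\chi_s$ from \eqref{eq:biased}. This is \eqref{eq:growth}.
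\end{proof}

\section{Counting the edges between components}\label{sec:edges}
We now show that components merge at a rate proportional to the product of their sizes. Define $t_0$ by $\chi_{t_0}=n^{3/10}$, and let $\kappa=\chi'_{t_0}/\chi_{t_0}^2=\Theta(1)$. We measure the error by
\[
 \Delta_s(v)=\E\sum_{A\neq B\in\fC_s}v(A)v(B)\Bigl|P(A,B)-\frac{\kappa|A||B|}n\Bigr|.
\]

\begin{proposition}[Merging rates are multiplicative]\label{prop:rates}
There is $\eta=o(1)$ such that $\Delta_s(v)\leq\eta n\chi_s^2\|v\|_4^2$ for all $s\in[t_0,t_*]$ and $v\geq0$.
\end{proposition}

The main step is a one-sided version at time $t_0$, in which the constant may depend on one of the two components. For nonempty $S$, let $\kappa(S)=\capa_{t_0}(S)/(\chi_{t_0}|S|)$.

\begin{lemma}[Law of large numbers along components]\label{lem:LLN}
We have
\[
 \E\sum_{S\neq B\in\fC_{t_0}}|S||B|\Bigl|P(S,B)-\frac{\kappa(S)|S||B|}n\Bigr|=o(n\chi_{t_0}^2).
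\]
\end{lemma}
\begin{proof}
Write $t=t_0$. Let $\bS$ be size-biased at time $t$, and run the process on $G-\bS$ with new clocks. In this proof $K_x(s)$ stands for $K_x^{\bS}(s)$, while $T,h,w,\chi$ still refer to $G$. Put $f=nP\one_{\bS}/|\bS|$, so that $\E f=Pw_t$ by \eqref{eq:biased}. For a set $A$ disjoint from $\bS$, define
\[
 \rho(A)=f(A)/|A|,\qquad\vartheta(A)=\arctan\rho(A),\qquad\Phi(A)=\sqrt{|A|^2+f(A)^2},
\]
all three being $0$ if $A$ is empty. Thus $\Phi(A)$ and $\vartheta(A)$ are the length and angle of the vector $(|A|,f(A))$. Let $\Psi(A,B)=\Phi(A)+\Phi(B)-\Phi(A\cup B)$ for disjoint $A,B$, and let $\Psi(A,A)=0$. The law of cosines gives
\begin{equation}\label{eq:defect}
 \Psi(A,B)\geq c\min\{|A|,|B|\}\,(\vartheta(A)-\vartheta(B))^2.
\end{equation}

\medskip\noindent\textbf{Step 1: choosing a scale.}
Let $F_s(x,y)=\E\bigl[|K_x(t)|\,\Psi(K_x(s),K_y(s))\bigm|\bS\bigr]$. For $s\leq t$, consider the sum over $A\in\fC_s^{\bS}$ of $\Phi(A)$ times the size of the component that contains $A$ at time $t$. It is nonnegative, and its expectation at $s=0$ is at most $n\ip{1+Pw_t}{h_t}\leq Cn\chi_t$. When the clock of $xy$ rings at time $s$, the sum drops by $|K_x(t)|\,\Psi(K_x(s-),K_y(s-))$. Delaying that clock does not change the second factor and cannot increase the first. So the expected total drop is at least $\frac12\int_0^t\E\sum_{x,y}P(x,y)F_s(x,y)\,ds$.

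On the other hand, $\chi_s\geq c\chi_s'/\chi_s$, so the integral of $\chi_s$ over the times $s\leq t$ with $\chi_s\geq n^{1/4}$ is $\Omega(\log n)$. We may therefore fix such a time $s$ with
\begin{equation}\label{eq:scale}
 \E\sum_{x,y}P(x,y)F_s(x,y)\leq Cn\chi_t\chi_s/\log n.
\end{equation}

\medskip\noindent\textbf{Step 2: moving the two vertices apart.}
Let $R=\lceil\log\log\log n\rceil$. Put $Q=P$ if $\lambda\geq\log\log n$, and $Q=N^R$ otherwise. In both cases $\|Q\|_F=o(\sqrt n)$. Each entry of $Q$ is a sum over walks, and we let $Q^{\bS}$ be the contribution of the walks that avoid $\bS$. We claim that
\begin{equation}\label{eq:apart}
 \E\sum_{x,y}Q^{\bS}(x,y)F_s(x,y)=o(n\chi_t\chi_s).
\end{equation}
For $Q=P$ this is \eqref{eq:scale}. Otherwise, take $x_0,\dots,x_R\notin\bS$ with consecutive vertices equal or adjacent, and add the edges of this walk in order to both $G(s)$ and $G(t)$. As $\Phi$ is subadditive, $\sum_{A\in\fC_s^{\bS}}\Phi(A)$ drops in total by at least the original value of $\Psi(K_{x_0}(s),K_{x_R}(s))$. In step $j$ it drops by the current value of $\Psi(K_{x_{j-1}}(s),K_{x_j}(s))$, and at that point $K_{x_{j-1}}(t)$ contains the original $K_{x_0}(t)$. Adding at most $R$ fixed edges to both graphs has the same effect on their law as conditioning these edges to be in $G(s)$. Since $s\geq1/2$, that event has probability at least $(4\lambda)^{-R}$. Hence
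\[
 F_s(x_0,x_R)\leq(4\lambda)^R\sum_{j=1}^RF_s(x_{j-1},x_j).
\]
Summing over walks bounds the left side of \eqref{eq:apart} by $CR(4\lambda)^R=o(\log n)$ times that of \eqref{eq:scale}. This proves the claim.

\medskip\noindent\textbf{Step 3: making the two components independent.}
Given $\bS$, define measures on nonempty sets by
\[
 \mu_x(A)=\chi_t^{-1}\E\bigl[|K_x(t)|;K_x(s)=A\bigm|\bS\bigr],\qquad\nu_x(A)=\chi_s^{-1}|A|\Pr[K_x(s)=A\mid\bS].
\]
The mass of $\mu_x$ is $\tilde w(x):=h_t^{\bS}(x)/\chi_t\leq w_t(x)$, and that of $\nu_x$ is at most $w_s(x)$. Let $v=(\chi_s/\chi_t)\Gamma_{s,t}\one$. By Lemma~\ref{lem:basic}(b) and \eqref{eq:time},
\begin{equation}\label{eq:density}
 \mu_x(A)\leq\frac{v(A)}{|A|}\,\nu_x(A),\qquad\|v\|_{20}\leq C.
\end{equation}

Take an independent copy $G'(s)$. For vertices $x,y$, let $A=K_x(s)$, and let $B'\supseteq B$ be as in Lemma~\ref{lem:basic}(a) with $S=\bS$. Define a measure $\Q$, of total mass at most $\ip{w_t}{Qw_s}\leq C$, by
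\[
 \int X\,d\Q=\frac1{n\chi_t\chi_s}\E\sum_{x,y}Q^{\bS}(x,y)\,|K_x(t)|\,|B'|\,X.
\]
On the event $y\notin K_x(t)$, the set $B$ has the conditional law of $K_y(s)$. Thus \eqref{eq:defect} and \eqref{eq:apart} give
\begin{equation}\label{eq:Q1}
 \int\frac{\min\{|A|,|B|\}}{|B'|}(\vartheta(A)-\vartheta(B))^2\,d\Q=o(1).
\end{equation}
Apply Lemma~\ref{lem:basic}(a) to the function $1+f$, and then average over $\bS$. With $v'=T_s(1+Pw_t)/\chi_s$, Lemma~\ref{lem:diagram}(b) yields
\[
 \int\frac{|B'\setminus B|+f(B'\setminus B)}{|B'|}\,d\Q\leq\frac1n\tr(QT_tD_{w_t}T_tD_{v'}T_t)=o(1).
\]
So $|B|/|B'|\to1$ and $\vartheta(B)-\vartheta(B')\to0$ in $\Q$-measure. Moreover, by \eqref{eq:tree}, \eqref{eq:density} and Lemma~\ref{lem:small}(b),
\[
 \int|B'|\,d\Q\leq\chi_s^{-1}\ip{Qw_t}{T_s(h_s^2)}\leq C\chi_s^2,\qquad\Q[|A|\leq\xi\chi_s^2]\leq\ip{Qw_s}\psi\leq C\xi^{1/4}.
\]
Hence $|B'|/|A|$ is tight under $\Q$. As $\vartheta$ is bounded, \eqref{eq:Q1} now implies $\int(\vartheta(A)-\vartheta(B'))^2\,d\Q=o(1)$.

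Given $\bS,x,y$, the pair $(A,B')$ is weighted by $\mu_x\otimes\nu_y$ under $\Q$. Also $\int(v(B')/|B'|)^2\,d\Q\leq\chi_s^{-1}\ip{Qw_t}{T_s(v^2)}\leq C$. By \eqref{eq:density} and the Cauchy--Schwarz inequality, we may replace $\nu_y$ by $\mu_y$, and obtain
\begin{equation}\label{eq:indep}
 \frac1n\E\sum_{x,y}Q^{\bS}(x,y)\,\tilde w(x)\tilde w(y)\,|U_x-U'_y|=o(1).
\end{equation}
Here, given $\bS$, the variables $U_x,U'_x$ are all independent and have the law of $\vartheta(A)$ under $\mu_x/\tilde w(x)$. For $x\in\bS$ we set them to $0$.

\medskip\noindent\textbf{Step 4: using the spectral gap.}
By \eqref{eq:delete} and \eqref{eq:tree},
\begin{equation}\label{eq:mass}
 \E\|w_t-\tilde w\|_1\leq\frac{\chi_t}n\E[w_t^2(\bS)]\leq\frac1n\ip{w_t^2}{T_t(h_t^2)}\leq\frac{C\chi_t^3}n=o(1).
\end{equation}
Also $\E\sum_{x,y}(Q-Q^{\bS})(x,y)\leq CR\,\E|\bS|\leq CR\chi_t^2=o(n)$. For fixed $\xi>0$, the pairs with $\tilde w(x),\tilde w(y)\geq\xi$ are controlled by \eqref{eq:indep}. By \eqref{eq:lower} and \eqref{eq:mass}, the expected $Q$-weight of the other pairs is an arbitrarily small multiple of $n$ when $\xi$ is small. Therefore
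\begin{equation}\label{eq:dirichlet}
 \frac1n\E\sum_{x,y}\phi(x)Q(x,y)\phi(y)(U_x-U'_y)^2=o(1).
\end{equation}
Condition on $\bS$, and put
\[
 \bar\vartheta=\frac1n\sum_x\phi(x)^2\E[U_x\mid\bS],\quad g(x)=\E[U_x\mid\bS]-\bar\vartheta,\quad\mathcal V=\frac1n\sum_x\phi(x)^2\E[(U_x-\bar\vartheta)^2\mid\bS].
\]
Then $\phi g$ is orthogonal to $\phi$, and $\|\phi g\|_2^2\leq\mathcal V$. Since $Q\phi=\phi$ and the other eigenvalues of $Q$ are at most $1-\delta/2$, the conditional version of the left side of \eqref{eq:dirichlet} equals $2\mathcal V-2\ip{\phi g}{Q(\phi g)}\geq\delta\mathcal V$. So $\E\mathcal V=o(1)$.

Let $\bA$ be a random set whose law given $\bS$ is $\frac1n\sum_x\mu_x$, with the missing mass placed on $\emptyset$. By \eqref{eq:mass}, $\Pr[\bA=\emptyset]=o(1)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:angle}
 \E|\vartheta(\bA)-\bar\vartheta|\leq C\|w_t\|_2(\E\mathcal V)^{1/2}+o(1)=o(1).
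\end{equation}

\medskip\noindent\textbf{Step 5: from angles to densities.}
Note that $\E[\rho(\bA)\mid\bS]=\ip f{\tilde w}=\kappa(\bS)\leq(Pw_t)(\bS)/|\bS|$. We claim that $\rho(\bA)$ is uniformly integrable. Fix $\xi>0$. Lemma~\ref{lem:small}(b), applied in $G$ at time $t$ to $Pw_t$, gives $\E[\rho(\bA);|\bS|\leq\xi\chi_t^2]\leq C\xi^{1/4}$. Applied at time $s$ to $v$, it gives with \eqref{eq:density}
\[
 \E[\rho(\bA);|\bA|\leq\xi\chi_s^2]\leq\frac1{n\chi_s}\E\sum_{A\in\fC_s^{\bS},\,|A|\leq\xi\chi_s^2}f(A)v(A)\leq\ip{Pw_t}\psi\leq C\xi^{1/4}.
\]
Let $\mathcal G$ be the remaining set of pairs $(\bS,A)$, and let $\nu$ be the measure on pairs that is $\frac1n\sum_x\nu_x$ given $\bS$. Write $X_r=T_rD_{w_r}T_r$. By \eqref{eq:tree},
\[
 \E\Bigl[\sum_{A\in\fC_s^{\bS},\,|A|>\xi\chi_s^2}\one_A\one_A^{\mathsf T}\Bigm|\bS\Bigr]\leq\frac{X_s}{\xi\chi_s},\qquad\E\bigl[ff^{\mathsf T};|\bS|>\xi\chi_t^2\bigr]\leq\frac{n\,PX_tP}{\xi\chi_t^2}.
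\]
As $\chi_s\geq n^{1/4}$, Lemma~\ref{lem:diagram}(c) yields
\[
 \int_{\mathcal G}\rho(A)^2\,d\nu\leq\frac{\tr(X_sPX_tP)}{\xi^2\chi_s^2\chi_t^2}\leq\frac{\|X_s\|_F\|X_t\|_F}{\xi^2\chi_s^2\chi_t^2}\leq\frac C{\xi^2}.
\]
Also $\int(v(A)/|A|)^4\,d\nu\leq\ip{w_s}{v^4}\leq C$. By \eqref{eq:density} and H\"older's inequality, $\E[\rho(\bA)^{3/2};\mathcal G]\leq C\xi^{-3/2}$. This proves the claim.

For fixed $J$, the variable $\min\{\rho(\bA),J\}$ is a Lipschitz function of $\vartheta(\bA)$. By \eqref{eq:angle}, it is within $o(1)$ in $L^1$ of a function of $\bS$, and hence of its conditional expectation given $\bS$. Uniform integrability now gives $\E|\rho(\bA)-\kappa(\bS)|=o(1)$. Splitting each component at time $t$ into components at time $s$, we conclude that
\[
 \E\sum_{B\in\fC_t^{\bS}}|B|\,\bigl|f(B)-\kappa(\bS)|B|\bigr|\leq n\chi_t\,\E|\rho(\bA)-\kappa(\bS)|=o(n\chi_t).
\]
By the definitions of $\bS$ and $f$, the left side is $1/\chi_t$ times the expression in the lemma.
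\end{proof}

Since $P(A,B)$ is symmetric, the lemma says that two typical components have almost the same value of $\kappa(\cdot)$. It remains to see that this common value is deterministic, and to pass to later times.

\begin{proof}[Proof of Proposition~\ref{prop:rates}]
We first work at time $t_0$. Applying Lemma~\ref{lem:LLN} in both orders gives
\begin{equation}\label{eq:sym}
 \E\sum_{A\neq B}|A|^2|B|^2|\kappa(A)-\kappa(B)|=o(n^2\chi^2).
\end{equation}
Let $A=K_x$, and let $B'\supseteq B$ be as in Lemma~\ref{lem:basic}(a), with $S=\emptyset$ and $s=t=t_0$. Consider the probability measure given by $\E^*X=(n\chi)^{-2}\sum_{x,y}\E[|A||B'|X]$. Under it, $A$ and $B'$ are independent size-biased components, and $\E^*\kappa(A)=\kappa$ by \eqref{eq:biased}. Since $\capa(B')\leq\capa(B)+(Ph)(B'\setminus B)$, we have
\[
 \kappa(B')-\kappa(A)\leq\frac{|B|}{|B'|}\,|\kappa(B)-\kappa(A)|+\frac{(Pw)(B'\setminus B)}{|B'|},
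\]
where the first term is $0$ if $B$ is empty. This term has mean $o(1)$ by \eqref{eq:sym}. So does the second, by Lemma~\ref{lem:basic}(a) and Lemma~\ref{lem:diagram}(b) with all entries of $Q$ equal to $1/n$. As $\kappa(A)$ and $\kappa(B')$ are independent and identically distributed, it follows that $\E^*|\kappa(A)-\kappa|=o(1)$. Hence Lemma~\ref{lem:LLN} gives
\[
 \Delta_{t_0}(\one)\leq o(n\chi^2)+n\chi^2\,\E^*|\kappa(A)-\kappa|=o(n\chi^2).
\]

For general $v\geq0$, we have the crude bound
\[
 \Delta_{t_0}(v^2)\leq n\ip{T(v^2)}{PT(v^2)}+\kappa n\|T(v^2)\|_1^2\leq Cn\chi^2\|v\|_4^4.
\]
As $v(A)^2\leq|A|\,v^2(A)$, the Cauchy--Schwarz inequality gives $\Delta_{t_0}(v)^2\leq\Delta_{t_0}(\one)\Delta_{t_0}(v^2)$. This proves the proposition at time $t_0$.

For $s\in[t_0,t_*]$, split each component at time $s$ into components at time $t_0$. The triangle inequality and Lemma~\ref{lem:basic}(b) give $\Delta_s(v)\leq\Delta_{t_0}(\Gamma_{t_0,s}v)$. By \eqref{eq:time}, $\|\Gamma_{t_0,s}v\|_4\leq C(\chi_s/\chi_{t_0})\|v\|_4$, which completes the proof.
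\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
We first prove Theorem~\ref{thm:main} with some $a,b=\Theta(1)$, and then identify these constants when $\lambda\to\infty$. As noted above, Theorem~\ref{thm:regular} is a special case.

\subsection{Proof of Theorem~\ref{thm:main}}
Take $\eta>0$ as in Proposition~\ref{prop:rates}, and put $\omega=\min\{\eta^{-1/10},\log n\}$, so that $\omega\to\infty$. Define $s\in[t_0,t_*]$, $a$ and $t_c$ by
\[
 \chi_s=n^{1/3}/\omega,\qquad a^3=m_2(s)/\chi_s^3,\qquad t_c=s+\omega n^{-1/3}/\kappa.
\]
By \eqref{eq:m2}, $a=\Theta(1)$. We will compare the process after time $s$ with a multiplicative random graph on the components of $G(s)$.

\begin{proposition}[Inside the window]\label{prop:window}
Let $u_n\to u$ and $t=t_c+a^2u_nn^{-1/3}/\kappa$. The component sizes of $G(t)$, in decreasing order and multiplied by $an^{-2/3}$, converge to $\boldsymbol\gamma(u)$ in distribution in $\ell^2$.
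\end{proposition}
\begin{proof}
Let $H$ be the graph on $\fC_s$ in which $A,B$ are adjacent if $G(t)$ has an edge between them. Given $\fC_s$, its edges are independent, with probabilities $1-e^{-(t-s)P(A,B)}$. Define $H_\times$ in the same way, with $\kappa|A||B|/n$ in place of $P(A,B)$. Couple the two graphs independently over pairs, so that they disagree on $AB$ with probability at most $(t-s)\bigl|P(A,B)-\kappa|A||B|/n\bigr|$. Let $H_\cap$ be their intersection. We measure a component of any of these graphs by the number of vertices of $G$ in it, and write $\Sigma(\cdot)$ for the sum of the squares of these sizes.

We first find the limit for $H_\times$. It is the graph of Theorem~\ref{thm:aldous} with $x_A=a|A|n^{-2/3}$ and $q=\omega/a^2+u_n$. Conditioning on $K_x$ shows that $\E[|K_x|^j|K_y|^j;K_x\neq K_y]\leq\E|K_x|^j\,\E|K_y|^j$. Hence
\[
 \operatorname{Var}\sum_{A\in\fC_s}|A|^{j+1}\leq n\,m_{2j+1}(s).
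\]
For $j=1,2$, this is $O(\chi_s^3/n)=O(\omega^{-3})$ times the square of the mean, by \eqref{eq:moments} and \eqref{eq:m2}. Therefore
\[
 \sigma_2=a^2\omega^{-1}(1+O_P(\omega^{-3/2})),\qquad\sigma_3=a^6\omega^{-3}(1+O_P(\omega^{-3/2})).
\]
Also $\E\sigma_4=O(\omega^{-5})$, so $\max_Ax_A=O_P(\omega^{-5/4})$. Thus the hypotheses of Theorem~\ref{thm:aldous} hold in probability. Applying it conditionally on $\fC_s$ gives the required limit for $H_\times$. In particular, $\Sigma(H_\times)\leq\omega n^{4/3}$ with probability $1-o(1)$.

Next we compare the three graphs. The difference $\Sigma(H)-\Sigma(H_\cap)$ counts ordered pairs of vertices of $G$ that are connected in $H$ but not in $H_\cap$. A path in $H$ joining such a pair uses an edge $AB$ on which the coupling fails. The two remaining parts of the path do not depend on the state of $AB$, and they show that the pair lies in $\mathcal P(A,B)$. By Lemma~\ref{lem:basic}(b),
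\[
 \E[\Sigma(H)-\Sigma(H_\cap)]\leq(t-s)\Delta_s(\Gamma_{s,t}\one).
\]
Here $t-s\leq C\omega n^{-1/3}$, so $\chi_t\leq C\omega^2n^{1/3}$ by Proposition~\ref{prop:above}, and $\|\Gamma_{s,t}\one\|_4\leq C\omega^3$. By Proposition~\ref{prop:rates}, the right side is $O(\eta\omega^5n^{4/3})=o(n^{4/3})$.

For $H_\times$, fix $A,B$ and condition on $\fC_s$ and on $H_\times-\{A,B\}$. Suppose that the latter graph has $\Sigma\leq\omega n^{4/3}$, as it does whenever $H_\times$ does. The size of the component of $A$ in $H_\times-B$, that of $B$ in $H_\times-A$, and the state of $AB$ in the coupling are independent. The first has mean at most $|A|(1+(t-s)\kappa\omega n^{1/3})\leq C\omega^2|A|$, and similarly for the second. Hence
\[
 \E\bigl[\Sigma(H_\times)-\Sigma(H_\cap);\,\Sigma(H_\times)\leq\omega n^{4/3}\bigr]\leq C\omega^4(t-s)\Delta_s(\one)=o(n^{4/3}).
\]

Finally, suppose that a decreasing sequence $(z_i)$ is obtained from a decreasing sequence $(y_i)$ by merging terms. Its partial sums dominate those of $(y_i)$, so summation by parts gives $\sum(z_i-y_i)y_i\geq0$. Thus $\sum(z_i-y_i)^2\leq\sum z_i^2-\sum y_i^2$, as observed in \cite{Ald}. The rescaled size sequences of $H$ and $H_\times$ are therefore both at $\ell^2$-distance tending to $0$ in probability from that of $H_\cap$.
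\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, apart from the last sentence]
Suppose $\eps^3n\to\infty$. At time $t_*-\eps$, \eqref{eq:time} gives $\chi=\Theta(1/\eps)$. Then \eqref{eq:moments} gives $\E|\cC_1|^6\leq Cn\eps^{-9}$, so $|\cC_1|=O_P(n^{2/3}/\sqrt{\eps^3n})$. At time $t_*+\eps$ we have Proposition~\ref{prop:above}. Since $|\cC_1|=\Theta_P(n^{2/3})$ at time $t_c$, by Proposition~\ref{prop:window}, these two statements force $t_c=t_*+O(n^{-1/3})$.

Now put
\[
 p_c=1-e^{-t_c/\lambda},\qquad b=\frac{a^2}{\kappa\lambda(e^{t_c/\lambda}-1)}.
\]
Proposition~\ref{prop:below} gives the estimate for $p_c$. For $t\in[1/2,2]$, the derivative $d\log p/dt=1/(\lambda(e^{t/\lambda}-1))$ is $\Theta(1)$ and itself has bounded derivative. So if $\eps_0$ is small, $p=(1\pm\eps)p_c$ corresponds to $t=t_*\pm\Theta(\eps)$ with $|t-t_*|\leq\beta/2$. This proves I and III. Likewise, $p=(1+bun^{-1/3})p_c$ corresponds to $t=t_c+a^2(u+o(1))n^{-1/3}/\kappa$, and II follows from Proposition~\ref{prop:window}.
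\end{proof}

\subsection{The constants when the degree grows}
Assume that $\lambda\to\infty$. We show that $w$ is then close to a multiple of $\phi$, and that the tree-graph bound on $m_2$ is asymptotically exact.

\begin{proof}[Proof of the last sentence of Theorem~\ref{thm:main}]
Work at time $t_0$ or $s$. Both are at most $1+o(1)$, so $w\leq o(1)+(1+o(1))Nw$. Iterating $j$ times and using \eqref{eq:gap}, we see that the positive part of $w-\Pi w$ has $2$-norm at most $C\zeta^j+o(1)$, for every fixed $j$. As $\ip\phi{w-\Pi w}=0$, it follows that $\|w-\Pi w\|_1\to0$. Since $\|w\|_1=1$ and $\|w\|_{20}\leq C$, we get $\bigl\|w-\phi/\|\phi\|_1\bigr\|_3\to0$. In particular, \eqref{eq:triangle} gives $\kappa=\|\phi\|_2^2/\|\phi\|_1^2+o(1)$.

Now work at time $s$. By \eqref{eq:tree}, $a^3\leq\|w\|_3^3$. For the converse, fix a vertex $x$. For a component $K$ of $G(s)-x$, let $\pi(K)=|K|(1-e^{-sP(\{x\},K)})$ be its size times the probability that it is joined to $x$. Three vertices of a connected graph are pairwise separated by at most one vertex. Hence $nm_2(s)\geq\sum_xY(x)$, where $Y(x)$ is the expected sum of $\pi(K_1)\pi(K_2)\pi(K_3)$ over ordered triples of distinct components of $G(s)-x$.

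Given some of these components, with union $K$, the expected sum of $\pi$ over the others is $h^K(x)-1$. By \eqref{eq:delete}, this lies between $h(x)-1-e(K)$ and $h(x)-1$, where $e(K)=\sum_{z\in K}T(x,z)h(z)$. Since $\pi(K)\leq2|K|P(\{x\},K)$, \eqref{eq:tree} gives
\[
 \E\sum_K\pi(K)e(K)\leq2\chi^2(PTD_wTD_wT)(x,x)=:\chi^2r(x).
\]
Summing over $K_3$, $K_2$ and $K_1$ in turn, we obtain $Y(x)\geq(h(x)-1)^3-3h(x)\chi^2r(x)$. By \eqref{eq:triangle}, $\|r\|_1=o(1)$. Keeping only the vertices with $w(x)\leq J$, and letting $J\to\infty$ slowly, gives $a^3\geq\|w\|_3^3-o(1)$.

Thus $a=\|\phi\|_3/\|\phi\|_1+o(1)$ and $b=a^2/\kappa+o(1)=\|\phi\|_3^2/\|\phi\|_2^2+o(1)$. The error terms may be dropped, because Proposition~\ref{prop:window} allows $u_n\to u$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
We have shown that a spectral gap, a flat eigenvector and a large enough spectral radius force the Erd\H{o}s--R\'enyi critical window. The last assumption is needed because a small part of an expander may percolate well before the rest. The following example is in the spirit of a construction of Krivelevich, Lubetzky and Sudakov \cite{KLS}.

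\begin{proposition}\label{prop:example}
There are $\delta>0$ and a sequence of cubic $\delta$-expanders such that $|\cC_1|\geq n^{0.7}$ with probability bounded away from zero at $p=0.85$, while $|\cC_1|/n\to0$ in probability at $p=0.9$. In particular, no choice of $p_c$ and $\eps_0>0$ satisfies both {\rm I} and {\rm III} of Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
Start with a cubic expander on $m$ vertices. Replace each edge by a chain of $\ell$ copies of $K_4$ minus an edge, linked by single edges so that the graph stays cubic. Subdivide $3\cdot2^{k-1}=\Theta(m^{0.95})$ of its edges once, and call the result $X$. For fixed $\ell$, this is an expander on $\Theta(m)$ vertices. Form $G$ by identifying the subdivision vertices with the leaves of a cubic tree of depth $k$.

For any vertex set $S$, the number of internal tree vertices in $S$ is at most the number of leaves in $S$ plus the number of edges leaving $S$. So $G$ inherits edge expansion from $X$, and has a spectral gap by Cheeger's inequality.

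At $p=0.9$, a chain is crossed with probability at most $0.9^\ell$. For large $\ell$, comparison with a subcritical branching process shows that with probability $1-o(1)$ all components of $X_p$ have size $O(\log m)$. Then $|\cC_1|=O(2^k\log m)=o(n)$. At $p=0.85$, the component of the root within the tree has size $\Omega(1.7^k)\geq n^{0.7}$ with probability bounded away from zero.
\end{proof}

Our proof makes no attempt to optimise the degree bound, and it says nothing when the gap tends to zero, as it does for the hypercube.

\begin{question}
How fast must $d_0$ grow as $\delta\to0$ in Theorem~\ref{thm:regular}?
\end{question}

Outside the window, Theorem~\ref{thm:main} is less precise than what is known for $K_n$. Above the window we determine the order of the largest component, but not its asymptotic size or that of the second largest.

\begin{question}
In the setting of Theorem~\ref{thm:main}, let $p=(1+\eps)p_c$ with $n^{-1/3}\ll\eps\ll1$. Is $|\cC_1|$ concentrated, and is $|\cC_2|=o(\eps n)$ with high probability?
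\end{question}

It would also be interesting to prove that the critical components converge as metric spaces, as they do on the hypercube \cite{BBN}.

\begin{thebibliography}{99}\small
\bibitem{AN} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, Largest random component of a $k$-cube, \emph{Combinatorica} 2 (1982).
\bibitem{Ald} D. Aldous, Brownian excursions, critical random graphs and the multiplicative coalescent, \emph{Ann. Probab.} 25 (1997).
\bibitem{BBBSW} J. Baslingker, S. Bhamidi, N. Broutin, S. Sen and X. Wang, Scaling limits and universality: critical percolation on weighted graphs converging to an $L^3$ graphon, arXiv:2303.10082.
\bibitem{BBLR} I. Benjamini, S. Boucheron, G. Lugosi and R. Rossignol, Sharp threshold for percolation on expanders, \emph{Ann. Probab.} 40 (2012).
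\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability, \emph{J. Appl. Probab.} 22 (1985).
\bibitem{BBSW} S. Bhamidi, N. Broutin, S. Sen and X. Wang, Scaling limits of random graph models at criticality: universality and the basin of attraction of the Erd\H{o}s--R\'enyi random graph, arXiv:1411.3417.
\bibitem{BBN} A. Blanc-Renaudie, N. Broutin and A. Nachmias, The scaling limit of critical hypercube percolation, arXiv:2401.16365.
\bibitem{BN} A. Blanc-Renaudie and A. Nachmias, Critical percolation on the discrete torus in high dimensions, arXiv:2512.19672.
\bibitem{Bol} B. Bollob\'as, The evolution of random graphs, \emph{Trans. Amer. Math. Soc.} 286 (1984).
\bibitem{BBCR} B. Bollob\'as, C. Borgs, J. Chayes and O. Riordan, Percolation on dense graph sequences, \emph{Ann. Probab.} 38 (2010).
\bibitem{BCHSS} C. Borgs, J. Chayes, R. van der Hofstad, G. Slade and J. Spencer, Random subgraphs of finite graphs: I. The scaling window under the triangle condition, \emph{Random Structures Algorithms} 27 (2005).
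\bibitem{CMW} M. Christoph, P. Morawski and Y. Wigderson, The critical probability for percolation on finite graphs, arXiv:2608.19145.
\bibitem{DM} V. Dewan and S. Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, \emph{Probab. Theory Related Fields} 185 (2023).
\bibitem{ER} P. Erd\H{o}s and A. R\'enyi, On the evolution of random graphs, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 5 (1960).
\bibitem{FKM} A. Frieze, M. Krivelevich and R. Martin, The emergence of a giant component in random subgraphs of pseudo-random graphs, \emph{Random Structures Algorithms} 24 (2004).
\bibitem{GP} S. Goswami and D. Pal, Critical level-set percolation on finite graphs and spectral gap, arXiv:2601.07802.
\bibitem{HN} R. van der Hofstad and A. Nachmias, Hypercube percolation, \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{Hut1} T. Hutchcroft, Power-law bounds for critical long-range percolation below the upper-critical dimension, \emph{Probab. Theory Related Fields} 181 (2021).
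\bibitem{Hut2} T. Hutchcroft, On the derivation of mean-field percolation critical exponents from the triangle condition, \emph{J. Stat. Phys.} 189 (2022).
\bibitem{KLS} M. Krivelevich, E. Lubetzky and B. Sudakov, Asymptotics in percolation on high-girth expanders, \emph{Random Structures Algorithms} 56 (2020).
\bibitem{Luc} T. \L uczak, Component behavior near the critical point of the random graph process, \emph{Random Structures Algorithms} 1 (1990).
\bibitem{Nac} A. Nachmias, Mean-field conditions for percolation on finite graphs, \emph{Geom. Funct. Anal.} 19 (2009).
\bibitem{NP} A. Nachmias and Y. Peres, Critical percolation on random regular graphs, \emph{Random Structures Algorithms} 36 (2010).
\end{thebibliography}
\end{document}
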